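\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\usepackage[british]{babel}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\KL}[2]{\mathrm{D}(#1\,\|\,#2)}
\DeclareMathOperator{\supp}{supp}

\title{Erd\H{o}s--Stone theorems with universal exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Erd\H{o}s showed in 1964 that an $n$-vertex hypergraph with a positive density of copies of an $s$-vertex hypergraph $F$ contains a blow-up of $F$ with clusters of size $\Omega((\log n)^{1/(s-1)})$. The exponent is expected to depend on the uniformity alone, as Nikiforov proved for graphs. We obtain such a bound for $3$-uniform hypergraphs: for every $F$, there are clusters of size $\Omega((\log n)^{1/3})$.

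The method has two further consequences. For every graph $F$, a density $\gamma$ of copies forces clusters of size $\Omega(\log n/\log(1/\gamma))$. This is optimal and confirms the conjectured sharp form of Nikiforov's theorem. Moreover, every colouring of quadruples has an almost monochromatic set of size $\Omega((\log n)^{1/4})$, however small the permitted error. The proofs rest on variational problems whose optimisers are hypercontractive.
\end{abstract}

\subjclass[2020]{05C35 (primary), 05C55, 05C65 (secondary)}
\keywords{Blow-ups, hypergraphs, Erd\H{o}s--Stone theorem}

\maketitle

\section{Introduction}

Let $F$ be a $k$-uniform hypergraph, or \emph{$k$-graph}, with $s$ vertices and at least one edge. Its \emph{blow-up} $F(m)$ has a cluster of $m$ vertices for each vertex of $F$, and each edge of $F$ contributes all $m^k$ transversals of its clusters. The theorem of Erd\H{o}s and Stone~\cite{ES46} and its extension to hypergraphs say that an $n$-vertex host whose density exceeds the Tur\'an density of $F$ by a constant contains $F(m)$, where $m$ grows with $n$. By supersaturation~\cite{ES83}, such a host has $\Omega(n^s)$ copies of $F$. Erd\H{o}s~\cite{Erd64} proved that this weaker assumption already gives
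\begin{equation}\label{eq:erdos}
m=\Omega\big((\log n)^{1/(s-1)}\big).
\end{equation}
In a random host, on the other hand, $m=O((\log n)^{1/(k-1)})$.

The two bounds differ in kind: the first exponent tends to zero as $F$ grows, and the second depends only on the uniformity. For graphs, the second is correct, by theorems of Bollob\'as and Erd\H{o}s~\cite{BE73} and Nikiforov~\cite{Nik08a,Nik08b}. For hypergraphs, the problem was taken up by R\"odl and Schacht~\cite{RS12}, but to our knowledge no exponent independent of $F$ has been obtained for any $k\ge3$. The question also matters for spanning structures. The hypergraph bandwidth theorem of Lang and Sanhueza-Matamala~\cite{LS24} is proved by covering the host with blow-ups of large auxiliary hypergraphs, and so it inherits the exponent of~\eqref{eq:erdos} for a very large $s$.

Our main result gives a universal exponent for $3$-graphs. Copies are labelled throughout.

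\begin{theorem}[Triple systems]\label{thm:triples}
For every $3$-graph $F$ on $s$ vertices and every $\gamma>0$, there are $c>0$ and $n_0$ such that each $3$-graph on $n\ge n_0$ vertices with at least $\gamma n^s$ copies of $F$ contains $F(m)$ for some
\[ m\ge c(\log n)^{1/3}. \]
\end{theorem}

The proof requires good control of graphs whose density is exponentially small in $m$. The tool that provides it also determines how Nikiforov's theorem depends on the density.

\begin{theorem}[Graphs]\label{thm:graphs}
For every graph $F$ on $s$ vertices, there is $c>0$ such that the following holds whenever $e^{-c\sqrt{\log n}}\le\gamma\le1/3$. Each graph on $n$ vertices with at least $\gamma n^s$ copies of $F$ contains $F(m)$ for some
\[ m\ge \frac{c\log n}{\log(1/\gamma)}. \]
\end{theorem}

In the Ramsey setting, we can go one uniformity higher.

\begin{theorem}[Quadruple systems]\label{thm:quadruples}
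For all $r\ge2$ and $d\ge4$, there are $c>0$ and $n_0$ such that each $r$-colouring of the quadruples of a set of size $n\ge n_0$ contains a monochromatic $K_d^{(4)}(m)$ for some
\[ m\ge c(\log n)^{1/4}. \]
\end{theorem}

These results compare with the upper bounds as follows.
\begin{itemize}
\item Theorem~\ref{thm:graphs} is best possible up to the value of $c$.
\item In Theorems~\ref{thm:triples} and~\ref{thm:quadruples}, the exponents no longer depend on the hypergraph that is blown up. They do not reach the values $1/2$ and $1/3$ suggested by random constructions.
\end{itemize}
The proofs of all three theorems are self-contained, apart from standard inequalities and Ramsey's theorem.

\subsection*{Organisation of the paper}
Section~\ref{sec:background} reviews earlier work and lists some applications. Section~\ref{sec:framework} contains general forms of Theorems~\ref{thm:triples} and~\ref{thm:graphs} and our main tool, the Star Lemma. The applications are derived in Section~\ref{sec:applications}. In Section~\ref{sec:steps}, we reduce everything to two propositions on cloning vertices. The Star Lemma is proved in Section~\ref{sec:stars}, and the two propositions in Sections~\ref{sec:free} and~\ref{sec:faithful}. Section~\ref{sec:conclusion} collects open problems.

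\section{Background and applications}\label{sec:background}

\subsection*{Graphs}
If the density of a graph exceeds the Tur\'an density of a clique by $\eps$, then the largest guaranteed blow-up of that clique has clusters of order $\log n/\log(1/\eps)$. This is due to Bollob\'as, Erd\H{o}s and Simonovits~\cite{BES76}, and Chv\'atal and Szemer\'edi~\cite{CS81} showed that the constant can be chosen independently of the clique.

Much less was known when one only assumes $\gamma n^s$ copies of $F$. Nikiforov~\cite{Nik08a,Nik08b} found clusters of size $\gamma^{O(1)}\log n$. After an improvement by R\"odl and Schacht~\cite{RS12}, Fox, Luo and Wigderson~\cite{FLW21} reached $\gamma^{1-1/e(F)+o(1)}\log n$. A random graph with edge probability $(2\gamma)^{1/e(F)}$ gives the upper bound $O(\log n/\log(1/\gamma))$, which has been conjectured to be the truth for every $F$ (see~\cite{FLW21,GHW}). Gir\~ao, Hunter and Wigderson~\cite{GHW} proved this for triangle-free $F$, leaving already the triangle open. Theorem~\ref{thm:graphs} proves the conjecture in full.

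\subsection*{Hypergraphs}
The exponent $1/(k-1)$ is attained for $k$-partite $F$~\cite{Erd64}. For complete $3$-graphs, the closest result we know is a Ramsey theorem of Conlon, Fox and Sudakov~\cite{CFS11}. Answering a question of Erd\H{o}s and Hajnal, they found a monochromatic $K_d^{(3)}(c\sqrt{\log n})$ in every $r$-colouring of triples. Their argument selects the colours as it goes along, so it does not yield a blow-up of a prescribed $3$-graph in a given host.

All but a proportion $6/d$ of the quadruples on the vertex set of $K_d^{(4)}(m)$ are edges. Thus Theorem~\ref{thm:quadruples} gives, for every $\eps>0$, a set of size $\Omega((\log n)^{1/4})$ in which one colour has density at least $1-\eps$. The growth of such sets is the subject of an old problem of Erd\H{o}s~\cite{Erd90}. Conlon, Fox and Sudakov~\cite{CFS10} obtained size $(\log n)^{\beta}$ in all uniformities, with $\beta$ depending on $\eps$, and raised the problem of removing this dependence for $k\ge4$ (see~\cite{CFS11}). Theorem~\ref{thm:quadruples} does so for $k=4$.

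\subsection*{Applications}
By supersaturation~\cite{ES83}, Theorem~\ref{thm:triples} contains a quantitative Erd\H{o}s--Stone theorem. Write $\tau(F)$ for the Tur\'an density of $F$.

\begin{corollary}
For every $3$-graph $F$ and $\eps>0$, there is $c>0$ such that, for large $n$, each $n$-vertex $3$-graph with at least $(\tau(F)+\eps)\binom n3$ edges contains $F(m)$ for some $m\ge c(\log n)^{1/3}$.
\end{corollary}

The covering method of~\cite{LS24} yields an almost spanning version with the same exponent. Write $\delta_d(G)$ for the minimum $d$-degree of $G$. For a $3$-graph $F$ and $d\in\{1,2\}$, let $\vartheta_d(F)$ be the infimum of all $\delta$ such that every sufficiently large $n$-vertex $3$-graph $G$ with $v(F)\mid n$ and $\delta_d(G)\ge\delta\binom{n-d}{3-d}$ has a perfect $F$-tiling. This threshold is unknown for most cliques; see~\cite{DHLP} for recent bounds.

\begin{corollary}\label{cor:tiling}
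For every $3$-graph $F$, $d\in\{1,2\}$ and $\eps>0$, there is $c>0$ such that the following holds for large $n$. If $G$ is an $n$-vertex $3$-graph with $\delta_d(G)\ge(\vartheta_d(F)+\eps)\binom{n-d}{3-d}$ and $1\le m\le c(\log n)^{1/3}$, then all but $\eps n$ vertices of $G$ can be covered by vertex-disjoint copies of $F(m)$.
\end{corollary}

Finally, Theorem~\ref{thm:graphs} bounds the $r$-colour Ramsey number of a blow-up in terms of that of the underlying graph.

\begin{corollary}\label{cor:ramsey}
For every graph $F$ with at least two edges, there is $K$ such that $R_r(F(m))\le R_r(F)^{Km}$ for all $r\ge2$ and $m\ge\log R_r(F)$.
\end{corollary}

\section{A framework for blow-ups}\label{sec:framework}

\subsection{Notation}
Logarithms are natural, and $z_+=\max\{z,0\}$. All probability spaces are finite. An \emph{atom} of a measure is the mass of a single point. When working in a given probability space, we discard its points of mass zero. Expectations, inner products and norms $\|\cdot\|_p$ refer to the given measure, or to the product measure if there are several variables. Any other measure is indicated by a subscript. A \emph{density function} is a non-negative function of mean one.

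Given $\Lambda\ge2$, we always write $q=\Lambda/(\Lambda-1)$ for the conjugate exponent. H\"older's inequality gives
\begin{equation}\label{eq:interpolation}
\|f\|_q\le\|f\|_1^{1-2/\Lambda}\|f\|_2^{2/\Lambda}.
\end{equation}

\subsection{Boxes}
We work directly with the set of copies of $F$. Let $V_1,\dots,V_s$ be sets of size $n$. For $C\subseteq V_1\times\dots\times V_s$ and $I\subseteq[s]$, let $\partial_IC$ be the projection of $C$ to the coordinates in $I$.

\begin{definition}[Box]
A \emph{$k$-box of size $m$} for $C$ consists of $m$-sets $U_i\subseteq V_i$, one for each $i\in[s]$, such that $\prod_{i\in I}U_i\subseteq\partial_IC$ for every $k$-set $I\subseteq[s]$.
\end{definition}

\begin{theorem}[$2$-boxes]\label{thm:2box}
For every $s\ge2$, there is $K$ with the following property. If $L,m\ge1$ and $\log n\ge KL(m+L)$, then every $C\subseteq V_1\times\dots\times V_s$ with $|C|\ge e^{-L}n^s$ has a $2$-box of size $m$.
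\end{theorem}

\begin{theorem}[$3$-boxes]\label{thm:3box}
For every $s\ge3$ and $0<\gamma\le 1$, there is $K$ with the following property. If $m\ge1$ and $\log n\ge Km^3$, then every $C\subseteq V_1\times\dots\times V_s$ with $|C|\ge\gamma n^s$ has a $3$-box of size $m$.
\end{theorem}

\subsection{Mixing}
The following weighted bipartite graphs take the place of regular pairs.

\begin{definition}[Mixing kernel]
Let $\Lambda\ge2$ and $L\ge1$, and let $Y$ and $X$ be probability spaces. A function $g\colon Y\times X\to[0,\infty)$ is \emph{$(\Lambda,L)$-mixing} if
\begin{enumerate}[(M1)]
\item $g(y,\cdot)$ and $g(\cdot,x)$ are density functions for all $y\in Y$ and $x\in X$, \hfill(balance)
\item $\|g\|_\Lambda\le e^L$, and \hfill(boundedness)
\item $\E[g(y,x)a(y)b(x)]\le\|a\|_q\|b\|_q$ for all non-negative $a$ and $b$. \hfill(hypercontractivity)
\end{enumerate}
\end{definition}

The definition is symmetric in $Y$ and $X$. One should think of $g$ as the normalised indicator of a graph of density $e^{-L}$. By (M3), the mean of $g$ on a rectangle of measure $e^{-R}$ is at most $e^{R/\Lambda}$.

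\begin{definition}[Star]
A \emph{$(\Lambda,L)$-star} consists of a probability space $Y$, called its \emph{centre}, probability spaces $X_1,\dots,X_r$, called its \emph{leaves}, and $(\Lambda,L)$-mixing kernels $g_j$ on $Y\times X_j$. For $x=(x_1,\dots,x_r)$, we write
\[ G_x(y)=\prod_{j=1}^r g_j(y,x_j)\qquad\text{and}\qquad Z(x)=\E_y\, G_x(y). \]
\end{definition}

So $Z(x)$ is the normalised number of common neighbours of $x_1,\dots,x_r$. Our main tool says that $Z$ is within about $L/\Lambda$ of $1$, even on sets of measure $e^{-L}$.

\begin{lemma}[Star Lemma]\label{lem:star}
For every $r\ge1$, there is $K_0\ge1$ such that each $(\Lambda,L)$-star with $r$ leaves has the following properties.
\begin{enumerate}[\upshape(a)]
\item If $2\le\ell\le\Lambda/r$, then $\E Z^\ell\le\E_x\|G_x\|_q^\ell\le\exp(2r^2\ell L/\Lambda)$.
\item If $h$ is a density function on $X_1\times\dots\times X_r$ with $\|h\|_2\le e^L$, then $\E[h\,(1-Z)_+]\le K_0L/\Lambda$.
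\end{enumerate}
\end{lemma}

\subsection{Methodology}
The proof of~\eqref{eq:erdos} replaces one vertex of $F$ at a time by $m$ clones. Each such step raises the density of the surviving copies to the power $m$, which results in the condition $\log n\gtrsim m^{s-1}$. We avoid this loss by reweighting the vertices and edges before each step. The weights solve an optimisation problem, and their optimality says that the relevant pairs of coordinates form mixing kernels. By the Star Lemma, adding a clone then costs only a factor $1-O(L/\Lambda)$ in weighted density. In return, the weights may concentrate on a proportion $e^{-\Lambda L}$ of the vertices. So the condition becomes $\log n\gtrsim\Lambda L$, and $s$ affects only the constants.

Several ingredients come from earlier work. The passage from upper bounds to lower bounds (Lemma~\ref{lem:positivity}) is the positivity argument of Kelley and Meka~\cite{KM23}, in the form developed for matrices by Kelley, Lovett and Meka~\cite{KLM24}. Filmus, Hatami, Hosseini and Kelman~\cite{FHHK24} used it to count subgraphs of sparse graphs, and Kelley and Lyu~\cite{KL25} sharpened the accompanying density increments. The entropy formulation of hypercontractivity used in Section~\ref{sec:faithful} is a standard duality; see~\cite{CC09}. The idea of fixing small sets first and thinning them at the end goes back to~\cite{BE73,CFS11,Nik08a}. What we add is a way of obtaining the exact inequality (M3), the resulting linear error term in the Star Lemma, and the two cloning procedures built on it.

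\section{Proofs of the applications}\label{sec:applications}

\begin{proof}[Proof of Theorems~\ref{thm:triples} and~\ref{thm:graphs}]
Let $k$ be the uniformity and $G$ the host. Put $V(F)=[s]$ and $V_1=\dots=V_s=V(G)$, and let $C$ be the set of copies of $F$. The coordinates of each element of $C$ are distinct. Hence the sets of a $k$-box for $C$ are pairwise disjoint, and they span a blow-up of $F$. Theorem~\ref{thm:triples} now follows from Theorem~\ref{thm:3box}.

For Theorem~\ref{thm:graphs}, let $L=\log(1/\gamma)\ge1$ and $m=\lceil c\log n/L\rceil$. Then $L(m+L)\le(c+2c^2)\log n$, so Theorem~\ref{thm:2box} applies if $c$ is small.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ramsey}]
Let $R=R_r(F)$ and $s=v(F)$. Since $F$ has two edges, $r\le R^2$. In an $r$-colouring of $K_n$ with $n\ge R$, every $R$-set contains a monochromatic $F$. So there are at least $\binom ns/\binom Rs\ge(n/R)^s$ monochromatic copies, and one colour has at least $R^{-s-2}n^s$ of them. Apply Theorem~\ref{thm:2box} to these with $L=(s+2)\log R$.
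\end{proof}

For Corollary~\ref{cor:tiling}, we use two lemmas of Lang and Sanhueza-Matamala. Constants in a hierarchy are chosen from left to right, each sufficiently small.

\begin{lemma}[Inheritance {\cite[Lemma 4.3]{LS24}}]\label{lem:inheritance}
Let $\eps\gg1/s\gg1/n$ and $\delta\ge0$, and let $G$ be an $n$-vertex $3$-graph with $\delta_d(G)\ge(\delta+\eps)\binom{n-d}{3-d}$. Then each vertex lies in at least $(1-e^{-\sqrt s})\binom{n-1}{s-1}$ sets $S$ of size $s$ with $\delta_d(G[S])\ge(\delta+\eps/2)\binom{s-d}{3-d}$.
\end{lemma}

\begin{lemma}[Almost perfect tiling {\cite[Lemma 7.8]{LS24}}]\label{lem:tuples}
Let $1/s,\eps\gg\beta\gg\alpha\gg1/n$, and let $Q$ be an $n$-vertex $s$-graph with $\delta_1(Q)\ge(1-1/s^2)\binom{n-1}{s-1}$. Then all but $\eps n/2$ vertices can be partitioned into tuples $(V_1,\dots,V_s)$ with $|V_1|=\dots=|V_s|\ge\alpha n$ such that $Q$ has density at least $\beta$ across any subsets $X_i\subseteq V_i$ with $|X_i|\ge\beta|V_i|$.
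\end{lemma}

\begin{proof}[Proof of Corollary~\ref{cor:tiling}]
Choose a large multiple $s$ of $v(F)$, and let $Q$ consist of the $s$-sets on which $G$ has a perfect $F$-tiling. By Lemma~\ref{lem:inheritance}, we may apply Lemma~\ref{lem:tuples} to $Q$, with $\beta\le\eps/2$.

Consider one of the resulting tuples, and suppose that its uncovered sets $X_i\subseteq V_i$ have a common size of at least $\beta|V_i|$. The tiling of an edge of $Q$ across these sets induces one of at most $s!$ tilings of the index set $[s]$. Hence the edges inducing the most frequent tiling form a subset of $X_1\times\dots\times X_s$ of density at least $\beta/s!$. By Theorem~\ref{thm:3box}, this subset has a $3$-box of size $m$. The box is perfectly tiled by copies of $F(m)$. We remove it and repeat, until less than a proportion $\beta$ of each tuple is left.
\end{proof}

\section{Main steps of the proofs}\label{sec:steps}

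\subsection{Free cloning}
The first cloning procedure measures sets by a weighted version of their density. Let $V_1,\dots,V_s$ be $n$-sets with the uniform measure. For $C\subseteq V_1\times\dots\times V_s$ and a given $\Lambda$, put
\begin{equation}\label{eq:rho}
\rho(C)=\max\Big\{\E\Big[\one_C(x)\prod_{i=1}^s a_i(x_i)\Big]\colon a_i\ge0\text{ and }\|a_i\|_q=1\text{ for all }i\Big\}.
\end{equation}
This quantity is monotone in $C$, and $\rho(C)\ge|C|/n^s$. Since $\E a_i\le1$, it does not decrease when we project away a coordinate.

\begin{proposition}[Free cloning]\label{pro:free}
For every $s\ge2$, there is $K$ such that the following holds for all $L\ge1$, all positive integers $t$ and $N$, all $\Lambda\ge K(L+t)$ and all $n\ge N^{2t}e^{10\Lambda L}$. Let $C\subseteq V_1\times\dots\times V_s$ satisfy $\rho(C)\ge e^{-L}$, let $\chi$ be an $N$-colouring of $V_1\times\dots\times V_s$, and let $W\subseteq V_1$ have size at most $\Lambda$. Then there are a $t$-set $U\subseteq V_1\setminus W$ and a set $D\subseteq C$ such that
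\begin{enumerate}[\upshape(i)]
\item $U\times\partial_jD\subseteq\partial_{1j}C$ for all $2\le j\le s$,
\item $\chi(u,x_2,\dots,x_s)$ is the same for all $u\in U$ and $x\in D$, and
\item $\rho(D)\ge\rho(C)N^{-t}\exp(-Kt^2L/\Lambda)$.
\end{enumerate}
\end{proposition}

By (iii), the set $D$ is not empty, so (i) implies $U\subseteq\partial_1C$. The word `free' refers to the fact that we have no control over the colour in (ii).

\subsection{Faithful cloning}
The second procedure handles only colourings of pairs. In return, it keeps the mean of an arbitrary test function bounded away from zero.

\begin{proposition}[Faithful cloning]\label{pro:faithful}
For every $r\ge1$ and $0<\gamma\le1$, there is $K$ such that the following holds for all integers $t\ge2$ and $N\ge3$ and all $\alpha\le\exp(-Kt\log^2N)$. Let $(V_0,\pi_0),\dots,(V_r,\pi_r)$ be probability spaces whose atoms are at most $\alpha$. Let $f\colon V_0\times\dots\times V_r\to[0,1]$ have mean at least $\gamma$, and let $\chi_j$ be an $N$-colouring of $V_0\times V_j$ for each $j\in[r]$. Then there are a $t$-set $U\subseteq\supp\pi_0$ and probability measures $\pi_j'$ on $\supp\pi_j$, for $j\in[r]$, such that
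\begin{enumerate}[\upshape(i)]
\item the atoms of each $\pi'_j$ are at most $\alpha^{1/4}$,
\item each $\chi_j$ is constant on $U\times\supp\pi_j'$, and
\item $f$ has mean at least $\gamma/8$ under the product of the uniform measure on $U$ and $\pi'_1,\dots,\pi'_r$.
\end{enumerate}
\end{proposition}

\subsection{Putting everything together}

For graphs, we add one vertex at a time.

\begin{proof}[Proof of Theorem~\ref{thm:2box}]
Let $K_1$ be the constant of Proposition~\ref{pro:free}, and set $\Lambda=2K_1(L+sm)$. If $K$ is large, then $n\ge e^{20\Lambda L}$. We apply the proposition $sm$ times, with $t=N=1$ and with $2L$ in place of $L$. Each coordinate plays the part of the first one $m$ times, and $W$ is the set of vertices already selected in that coordinate. After each application, we continue with $D$ in place of $C$.

Initially $\rho\ge e^{-L}$, and each application multiplies $\rho$ by at least $e^{-2K_1L/\Lambda}\ge e^{-L/(sm)}$. So the hypothesis $\rho\ge e^{-2L}$ holds throughout, and we obtain $m$-sets $U_1,\dots,U_s$.

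Suppose that $u\in U_i$ was selected before $v\in U_j$, where $i\ne j$. Let $D$ be the set produced together with $u$. All later sets are contained in $D$, so $v\in\partial_jD$. By (i), we have $(u,v)\in\partial_{ij}C$.
\end{proof}

For triple systems, we encode the triples through earlier clusters as colours of pairs.

\begin{proof}[Proof of Theorem~\ref{thm:3box}]
Put $\gamma_i=\gamma/8^i$, $t=\lceil m/\gamma_s\rceil$ and $N=2^{st}$. Add a dummy $n$-set $V_{s+1}$. For $i=0,\dots,s$, we construct $t$-sets $U_a\subseteq V_a$ for $a\le i$ and probability measures $\pi_l$ on $V_l$ for $i<l\le s+1$. Write $S_l=U_l$ for $l\le i$ and $S_l=\supp\pi_l$ for $l>i$. We require the following.
\begin{enumerate}[({A}1)]
\item The atoms of each $\pi_l$ are at most $n^{-1/4^i}$.
\item If $x_a\in U_a$ is uniform for $a\le i$ and $x_l\sim\pi_l$ for $l>i$, all independently, then $(x_1,\dots,x_s)\in C$ with probability at least $\gamma_i$.
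\item If $a<b<l\le s$, $b\le i$ and $u\in U_a$, then $\{u\}\times U_b\times S_l$ is either contained in or disjoint from $\partial_{abl}C$.
\end{enumerate}

For $i=0$, take the uniform measures. Suppose that stage $i-1$ is complete. Let $f(x_i,\dots,x_{s+1})$ be the proportion of tuples in $U_1\times\dots\times U_{i-1}$ that form an element of $C$ together with $(x_i,\dots,x_s)$. By (A2), its mean is at least $\gamma_{i-1}$. For $i<l\le s$, colour $(v,w)\in V_i\times V_l$ by
\[ \chi_l(v,w)=\{(a,u)\colon a<i,\ u\in U_a,\ (u,v,w)\in\partial_{ail}C\}, \]
and let $\chi_{s+1}$ be constant. Each colouring has at most $N$ colours. Since $t\log^2N=O_{s,\gamma}(m^3)$, we may apply Proposition~\ref{pro:faithful} with $V_i$ in place of $V_0$ and $\alpha=n^{-1/4^{i-1}}$, provided that $K$ is large. This gives $U_i$ and new measures satisfying (A1), (A2) and the case $b=i$ of (A3). The cases $b<i$ persist because the sets $S_l$ only shrink.

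After stage $s$, call $u\in U_a$ \emph{full} if $\{u\}\times U_b\times U_l\subseteq\partial_{abl}C$ whenever $a<b<l\le s$. By (A3), every coordinate of every element of $C\cap(U_1\times\dots\times U_s)$ is full. By (A2), each $U_a$ therefore has at least $\gamma_st\ge m$ full vertices. Any choice of $m$ full vertices from each $U_a$ is a $3$-box.
\end{proof}

For quadruples, the conditions imposed by two earlier clusters concern only pairs of later vertices. Free cloning respects all such conditions.

\begin{proof}[Proof of Theorem~\ref{thm:quadruples}]
Let $\varphi$ be the colouring. Let $R$ be the $r$-colour Ramsey number of $K_d^{(4)}$, put $s=R+1$, and choose disjoint sets $V_1,\dots,V_s$ of size $\lfloor n/s\rfloor$. Let $K$ be large enough for Proposition~\ref{pro:free} with any number of coordinates between $2$ and $s$. For $m=\lceil c(\log n)^{1/4}\rceil$, set
\[ t=r^{s^3}m,\qquad N=r^{s^3t},\qquad L=s(t\log N+t^2)\qquad\text{and}\qquad\Lambda=K(L+t). \]
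Both $L$ and $\Lambda$ are $O_{r,d}(m^2)$. So $\lfloor n/s\rfloor\ge N^{2t}e^{10\Lambda L}$ if $c$ is small and $n$ is large.

Start with $C^1=V_1\times\dots\times V_s$. For $j=1,\dots,R$, suppose that we have $t$-sets $U_1,\dots,U_{j-1}$ and a set $C^j\subseteq V_j\times\dots\times V_s$ with $\rho(C^j)\ge e^{-(j-1)L/s}$. Colour $(x_j,\dots,x_s)$ by the list of all values
\[ \varphi(u,x_j,x_a,x_b)\qquad\text{with }u\in U_1\cup\dots\cup U_{j-1}\text{ and }j<a<b\le s. \]
There are at most $N$ such lists. Proposition~\ref{pro:free}, with $W=\emptyset$, gives a $t$-set $U_j\subseteq V_j$ and a set $D\subseteq C^j$. Let $C^{j+1}$ be the projection of $D$ to the coordinates after $j$. Then $\rho(C^{j+1})\ge\rho(C^j)N^{-t}e^{-t^2}\ge e^{-jL/s}$, so the construction continues.

Let $i<j<a<b\le R$, and take vertices $u_i,u_j,u_a,u_b$ from the corresponding sets. We have $u_b\in\partial_bC^b\subseteq\partial_bC^{a+1}$. Hence (i) at step $a$ gives $(u_a,u_b)\in\partial_{ab}C^a\subseteq\partial_{ab}C^{j+1}$. By (ii) at step $j$, the colour $\varphi(u_i,u_j,u_a,u_b)$ thus depends only on $u_i$ and the indices $j,a,b$.

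This assigns one of at most $r^{s^3}$ types to each vertex of $U_i$. Keep $m$ vertices of the same type in each $U_i$. The colour of a quadruple meeting four of these sets now depends only on their indices, and the choice of $R$ gives a monochromatic $K_d^{(4)}(m)$.
\end{proof}

\section{Stars}\label{sec:stars}

In this section, we prove Lemma~\ref{lem:star}.

\subsection{The upper bound}

\begin{proof}[Proof of Lemma~\ref{lem:star}(a)]
The first inequality holds because $Z(x)=\|G_x\|_1\le\|G_x\|_q$. For the second, let $G^i_x$ and $Z_i$ be the functions belonging to the first $i$ leaves. Put $M_i=(\E_x\|G_x^i\|_q^\ell)^{1/\ell}$, with $M_0=1$.

By (M3) and duality, the function $x_i\mapsto\E_y[g_i(y,x_i)a(y)]$ has $\Lambda$-norm at most $\|a\|_q$ for every $a\ge0$. Taking $a=G_x^{i-1}$ and using $\ell\le\Lambda$, we get $\|Z_i\|_\ell\le M_{i-1}$. Moreover, since $\ell\ge2$ and $i\ell\le\Lambda$, H\"older's inequality and (M2) give
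\[ \big(\E_x\|G_x^i\|_2^\ell\big)^{1/\ell}\le\big(\E_{x,y}\,G_x^i(y)^\ell\big)^{1/\ell}\le\prod_{j\le i}\|g_j\|_{i\ell}\le e^{iL}. \]
Apply~\eqref{eq:interpolation} to $G_x^i$, and then H\"older's inequality in $x$. This yields
\[ M_i\le\|Z_i\|_\ell^{1-2/\Lambda}e^{2iL/\Lambda}\le\max\{1,M_{i-1}\}\,e^{2iL/\Lambda}. \]
Hence $M_r\le e^{r(r+1)L/\Lambda}\le e^{2r^2L/\Lambda}$.
\end{proof}

\subsection{The lower bound}

We begin with the positivity argument of~\cite{KLM24,KM23}. A prime denotes an independent copy.

\begin{lemma}[Positivity]\label{lem:positivity}
Let $\xi$ and $\eta$ be independent random density functions on a probability space $Y$. Let $2\le p\le\ell$ be integers with $p$ even, and let $B>0$. If $\E\langle\xi,\xi'\rangle^\ell\le B^p$ and $\E\langle\eta,\eta'\rangle^\ell\le B^p$, then
\[ \E\big(\langle\xi,\eta\rangle-1\big)^p\le(Bp/\ell)^p. \]
\end{lemma}

\begin{proof}
Define functions on $Y^j$ by $S_j=\E(\xi-1)^{\otimes j}$ and $T_j=\E(\eta-1)^{\otimes j}$. Since $\xi$ and $\xi'$ have mean one, $\langle\xi,\xi'\rangle=1+\langle\xi-1,\xi'-1\rangle$. Therefore
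\[ B^p\ge\sum_{j=0}^\ell\binom\ell j\E\langle\xi-1,\xi'-1\rangle^j=\sum_{j=0}^\ell\binom\ell j\|S_j\|_2^2\ge(\ell/p)^p\|S_p\|_2^2. \]
The same bound holds for $T_p$. Finally, $\E(\langle\xi,\eta\rangle-1)^p=\langle S_p,T_p\rangle\le\|S_p\|_2\|T_p\|_2$.
\end{proof}

\begin{lemma}[Lower tail]\label{lem:tail}
For every $r\ge1$, there is $A_r\ge 1$ such that each $(\Lambda,L)$-star with $r$ leaves satisfies
\[ \Pr\big(Z<1-A_rp/\Lambda\big)\le re^{-4p}\qquad\text{for every even integer }p\ge L. \]
\end{lemma}

\begin{proof}
If $r=1$, then $Z=1$ by (M1), and we take $A_1=1$. For $r\ge2$, put $A=A_{r-1}+8r^2$ and $A_r=3e^{10}A$. We may assume that $A_rp<\Lambda$, since $Z\ge0$. Then $\ell=\lfloor\Lambda/A\rfloor$ satisfies $\ell\ge\Lambda/(2A)\ge p$.

Let $\tilde G_x$ and $\tilde Z$ be the functions belonging to the first $r-1$ leaves, and let $\mathcal E$ be the event that $\tilde Z(x)\ge1-A_{r-1}p/\Lambda$. By induction, $\mathcal E$ fails with probability at most $(r-1)e^{-4p}$. For random $x$, define
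\[ \xi=\begin{cases}\tilde G_x/\tilde Z(x)&\text{if $\mathcal E$ holds,}\\ 1&\text{otherwise,}\end{cases}\qquad\text{and}\qquad\eta=g_r(\cdot,x_r). \]
These are independent random density functions on the centre.

The inner product $\langle\tilde G_x,\tilde G_{x'}\rangle$ is the function $Z$ of a star with $2r-2$ leaves. By Lemma~\ref{lem:star}(a), its $\ell$th moment is at most $\exp(8r^2\ell L/\Lambda)\le e^p$. In the same way, $\E\langle\eta,\eta'\rangle^\ell\le e^p$. If $\mathcal E$ fails for $x$ or for $x'$, then $\langle\xi,\xi'\rangle=1$. Using $1-z\ge e^{-2z}$ for $0\le z\le1/2$, we obtain
\[ \E\langle\xi,\xi'\rangle^\ell\le1+(1-A_{r-1}p/\Lambda)^{-2\ell}e^p\le1+e^{5p}\le e^{6p}. \]
By Lemma~\ref{lem:positivity} and Markov's inequality, $\langle\xi,\eta\rangle\ge1-e^{10}p/\ell$ except with probability at most $e^{-4p}$. If this and $\mathcal E$ both hold, then
\[ Z=\tilde Z\,\langle\xi,\eta\rangle\ge1-(A_{r-1}+2e^{10}A)p/\Lambda\ge1-A_rp/\Lambda.\qedhere \]
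\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:star}(b)]
Let $p_0\le L+2$ be the least even integer that is at least $L$. For even $p\ge p_0$, let $I_p$ be the indicator of the event $Z<1-A_rp/\Lambda$. By Lemma~\ref{lem:tail} and the Cauchy--Schwarz inequality, $\E[hI_p]\le\sqrt r\,e^{L-2p}\le\sqrt r\,e^{-p}$. Moreover,
\[ (1-Z)_+\le\frac{A_r}{\Lambda}\Big(p_0+2\sum_{p\ge p_0\text{ even}}I_p\Big). \]
Hence $\E[h(1-Z)_+]\le A_r(L+2+\sqrt r)/\Lambda$, which suffices as $L\ge1$.
\end{proof}

\section{Free cloning}\label{sec:free}

The optimal weights in~\eqref{eq:rho} make all pairs of coordinates mixing at once.

\begin{lemma}[Optimal weights]\label{lem:weights}
Suppose that $\rho(C)\ge e^{-L}$. Then there is a probability measure $P$ on $C$, with marginals $\mu_1,\dots,\mu_s$ and with density function $h$ relative to $\mu_1\times\dots\times\mu_s$, such that the following holds. All norms refer to the measures $\mu_i$.
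\begin{enumerate}[\upshape(a)]
\item The atoms of each $\mu_i$ are at most $e^{\Lambda L}/n$.
\item $\|h\|_\Lambda\le e^L$.
\item For every $D\subseteq C$ and all non-negative $b_1,\dots,b_s$,
\[ \E_P\Big[\one_D(x)\prod_ib_i(x_i)\Big]\le\frac{\rho(D)}{\rho(C)}\prod_i\|b_i\|_q. \]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\rho=\rho(C)$, let $a_1,\dots,a_s$ attain the maximum in~\eqref{eq:rho}, and set
\[ P(x)=\frac{\one_C(x)\prod_ia_i(x_i)}{\rho\, n^s}. \]
Let $\phi_i(v)$ be the uniform average of $\one_C(x)\prod_{j\ne i}a_j(x_j)$ over all $x$ with $x_i=v$. Note that $\phi_i\le1$. The function $a_i$ maximises $\E[a\phi_i]$ subject to $\|a\|_q=1$ under the uniform measure, and the maximum is $\rho$. So the equality case of H\"older's inequality gives $\phi_i=\rho a_i^{q-1}$. As $(q-1)\Lambda=q$, it follows that
\[ \mu_i(v)=\frac{a_i(v)^q}n=\frac{(\phi_i(v)/\rho)^\Lambda}{n}\le\frac{e^{\Lambda L}}n. \]
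This is (a). Next, $h=\rho^{-1}\one_C\prod_ia_i^{1-q}$, and so $\|h\|_\Lambda^\Lambda\le\rho^{-\Lambda}\prod_i\E_{\mu_i}a_i^{-q}\le\rho^{-\Lambda}$, which is (b). Finally, the $q$-norm of $a_ib_i$ under the uniform measure equals the $q$-norm of $b_i$ under $\mu_i$. So (c) follows by using the functions $a_ib_i$ in the definition of $\rho(D)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:free}]
Let $K_0$ be the constant of the Star Lemma for $s-1$ leaves, and put $K=2(K_0+s+1)$ and $\sigma=t^2L/\Lambda$. Since $t\le\Lambda/K$, we have $1/\Lambda\le\sigma\le\Lambda L/K$.

\medskip\noindent\emph{Step 1: Finding a star.}
Take $P$ from Lemma~\ref{lem:weights}, and equip each $V_i$ with $\mu_i$. For $j\ge2$, let $g_j$ be the density function of $(x_1,x_j)$ under $P$. It satisfies (M1) by definition. It satisfies (M2) because it is a conditional expectation of $h$, and (M3) by part (c) with $D=C$. So we have a $(\Lambda,L)$-star with centre $V_1$.

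The density function of $(x_2,\dots,x_s)$ under $P$ is also a conditional expectation of $h$, so its $2$-norm is at most $e^L$. Lemma~\ref{lem:star}(b) gives $\E_PZ\ge1-K_0L/\Lambda\ge e^{-2K_0L/\Lambda}$. For a colour $c$, let $Z_c(x)$ be the contribution to $Z(x)$ of those $y$ with $\chi(y,x_2,\dots,x_s)=c$. Fix $c$ with $\E_PZ_c\ge\E_PZ/N$. By Jensen's inequality,
\[ \E_PZ_c^t\ge\lambda,\qquad\text{where }\lambda=N^{-t}e^{-2K_0\sigma}. \]

\medskip\noindent\emph{Step 2: Sampling the clones.}
Let $u=(u_1,\dots,u_t)$ consist of independent samples from $\mu_1$, and put
\[ b_j^u(x_j)=\prod_{i=1}^tg_j(u_i,x_j)\qquad\text{and}\qquad w(u)=\prod_{j=2}^s\|b_j^u\|_q. \]
Let $D_u$ be the set of $x\in\supp P$ such that $b_j^u(x_j)>0$ for all $j\ge2$ and $\chi(u_i,x_2,\dots,x_s)=c$ for all $i$. Then $\{u_1,\dots,u_t\}$ and $D_u$ satisfy (i) and (ii). Expanding $Z_c^t$ and applying Lemma~\ref{lem:weights}(c), we obtain
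\begin{equation}\label{eq:free}
\lambda\le\E_u\E_P\Big[\one_{D_u}(x)\prod_{j=2}^sb_j^u(x_j)\Big]\le\E_u\Big[w(u)\frac{\rho(D_u)}{\rho(C)}\Big].
\end{equation}
For fixed $j$, the function $b_j^u$ is the function $G_u$ of a star with centre $V_j$ and $t$ leaves equal to $V_1$. Since $2s\le\Lambda/t$, H\"older's inequality and Lemma~\ref{lem:star}(a) give
\[ \|w\|_2\le\prod_{j=2}^s\big(\E_u\|b_j^u\|_q^{2s}\big)^{1/(2s)}\le e^{2s\sigma}. \]

\medskip\noindent\emph{Step 3: Discarding repetitions.}
Call $u$ \emph{bad} if it has a repeated entry or an entry in $W$. By Lemma~\ref{lem:weights}(a), this has probability at most $t(t+\Lambda)e^{\Lambda L}/n\le2\Lambda^2N^{-2t}e^{-9\Lambda L}$. As $\rho(D_u)\le\rho(C)$, the Cauchy--Schwarz inequality shows that bad tuples contribute at most
\[ 2\Lambda N^{-t}e^{-4\Lambda L+2s\sigma}\le2\Lambda e^{-3\Lambda L}\lambda\le\lambda/\Lambda \]
to the right-hand side of~\eqref{eq:free}. Since $\E w\le e^{2s\sigma}$, some tuple $u$ that is not bad satisfies
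\[ \frac{\rho(D_u)}{\rho(C)}\ge(1-1/\Lambda)\lambda e^{-2s\sigma}\ge N^{-t}e^{-K\sigma}. \]
Take $U=\{u_1,\dots,u_t\}$ and $D=D_u$.
\end{proof}

\section{Faithful cloning}\label{sec:faithful}

To keep track of a test function, we optimise over edge weights as well as vertex weights. Write $\KL QP=\E_Q\log(Q/P)$ for relative entropy. We use three standard facts. Relative entropy is non-negative. Relative to a product measure, it is at least the sum of the relative entropies of the marginals. Finally, Jensen's inequality gives, for $a\ge0$,
\begin{equation}\label{eq:gibbs}
\E_Q\log a-\tfrac1q\KL Q\mu\le\tfrac1q\log\E_\mu a^q.
\end{equation}

\subsection{Finding a star}
In the setting of Proposition~\ref{pro:faithful}, write $\pi=\pi_0\times\dots\times\pi_r$. A probability measure $P$ on $\supp\pi$ is \emph{admissible} if, under $P$, the coordinates $x_1,\dots,x_r$ are conditionally independent given $x_0$, and each $\chi_j(x_0,x_j)$ is constant.

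\begin{lemma}[Faithful star]\label{lem:faithful}
Let $L=(2r/\gamma)\log N$ and $\Lambda\ge2$. Then there is an admissible measure $P$, with marginals $\mu_0,\dots,\mu_r$, such that
\begin{enumerate}[\upshape(a)]
\item $\E_Pf\ge\gamma/2$,
\item $\mu_j\le e^{\Lambda L}\pi_j$ for $0\le j\le r$, and
\item for each $j\in[r]$, the density function $g_j$ of $(x_0,x_j)$ relative to $\mu_0\times\mu_j$ is $(\Lambda,L)$-mixing.
\end{enumerate}
\end{lemma}

\begin{proof}
For a probability measure $Q$ on $\supp\pi$ with marginals $Q_0,\dots,Q_r$, let
\[ \Phi(Q)=\KL Q\pi-\frac1q\sum_{j=0}^r\KL{Q_j}{\pi_j}. \]
Then $0\le\Phi(Q)\le\KL Q\pi$. Conditional independence is expressed by polynomial equations, so the admissible measures form a compact set. Choose an admissible $P$ that maximises $\E_Pf-\Phi(P)/L$, and let $\kappa$ be the maximum.

Conditioning on the values of $\chi_1,\dots,\chi_r$ writes $\pi$ as a mixture of at most $N^r$ admissible measures. Their average relative entropy with respect to $\pi$ is the entropy of the colour vector, which is at most $r\log N=\gamma L/2$. Hence $\kappa\ge\gamma/2$, and (a) follows.

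\medskip\noindent\emph{Step 1: Optimality conditions.}
Put $w_j=\mu_j/\pi_j$. By conditional independence, $P/\pi=\prod_{j=0}^rw_j\prod_{j=1}^rg_j$. On the support of $P$, define
\[ \psi=\log\frac P\pi-\frac1q\sum_{j=0}^r\log w_j=\sum_{j=1}^r\log g_j+\frac1\Lambda\sum_{j=0}^r\log w_j. \]
Every probability measure $Q$ on $\supp P$ satisfies
\[ \Phi(Q)=\E_Q\psi+\Delta(Q),\qquad\text{where}\qquad\Delta(Q)=\KL QP-\frac1q\sum_{j=0}^r\KL{Q_j}{\mu_j}. \]

Fix $j\in[r]$. Call such a measure $Q$ a \emph{tilt} if $Q/P$ depends only on $(x_0,x_j)$. Tilts are admissible. If $Q$ is a tilt, then so is $P+\eps(Q-P)$ for all sufficiently small $\eps$ of either sign, and $\Delta(P+\eps(Q-P))=O(\eps^2)$. By maximality, the term of the objective that is linear in $\eps$ must vanish. Thus
\begin{equation}\label{eq:first}
\E_Q[f-\psi/L]=\kappa\qquad\text{for every tilt }Q.
\end{equation}
The objective at a tilt $Q$ is therefore $\kappa-\Delta(Q)/L$. Using maximality again, we get $\Delta(Q)\ge0$, and in particular
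\begin{equation}\label{eq:second}
\KL QP\ge\tfrac1q\KL{Q_0}{\mu_0}+\tfrac1q\KL{Q_j}{\mu_j}\qquad\text{for every tilt }Q.
\end{equation}

\medskip\noindent\emph{Step 2: Hypercontractivity.}
Property (M1) holds by definition. For (M3), let $a,b\ge0$ and suppose that $S=\E_P[a(x_0)b(x_j)]$ is positive. Consider the tilt $Q=abP/S$. By~\eqref{eq:second} and~\eqref{eq:gibbs},
\[ \log S=\E_Q\log a+\E_Q\log b-\KL QP\le\log\|a\|_q+\log\|b\|_q. \]

\medskip\noindent\emph{Step 3: Boundedness.}
For $0\le l\le r$ and every probability measure $\nu$ on $\supp\mu_l$, we have
\begin{equation}\label{eq:nonnegative}
\E_\nu\Big[\log\frac\nu{\mu_l}+\frac1\Lambda\log w_l\Big]=\frac1q\KL\nu{\mu_l}+\frac1\Lambda\KL\nu{\pi_l}\ge0.
\end{equation}
Suppose that $g_j(y,v)>0$, and let $Q$ be $P$ conditioned on $(x_0,x_j)=(y,v)$. This is a tilt, so~\eqref{eq:first} gives $\E_Q\psi\le L$. For $l\notin\{0,j\}$, the law of $x_l$ under $Q$ is $g_l(y,\cdot)\mu_l$. By~\eqref{eq:nonnegative}, the two terms of $\psi$ with index $l$ together have non-negative mean. It follows that
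\begin{equation}\label{eq:pointwise}
\log g_j(y,v)+\frac1\Lambda\log w_0(y)+\frac1\Lambda\log w_j(v)\le L.
\end{equation}
Hence $\|g_j\|_\Lambda^\Lambda\le e^{\Lambda L}\,\E_{\mu_0}[1/w_0]\,\E_{\mu_j}[1/w_j]\le e^{\Lambda L}$. This is (M2), and completes (c).

Finally, average~\eqref{eq:pointwise} over $v\sim g_j(y,\cdot)\mu_j$ and use~\eqref{eq:nonnegative}. This gives $w_0(y)\le e^{\Lambda L}$. Averaging over $y\sim g_j(\cdot,v)\mu_0$ instead gives $w_j(v)\le e^{\Lambda L}$. This proves (b).
\end{proof}

\subsection{Sampling the clones}

\begin{proof}[Proof of Proposition~\ref{pro:faithful}]
Let $K_0$ be the constant of the Star Lemma for $r$ leaves, and set
\[ L=(2r/\gamma)\log N\qquad\text{and}\qquad\Lambda=(4r^2+10K_0/\gamma)\,tL. \]
Then $\Lambda L=O_{r,\gamma}(t\log^2N)$. So for $K$ large, we have
\begin{equation}\label{eq:alpha}
e^{\Lambda L}\le\alpha^{-1/4}\qquad\text{and}\qquad2t\alpha^{1/8}e^{rtL}\le\gamma/10.
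\end{equation}
Take $P$ from Lemma~\ref{lem:faithful}, and equip each $V_j$ with $\mu_j$. All atoms are now at most $\alpha^{3/4}$. The kernels $g_j$ form a $(\Lambda,L)$-star with centre $V_0$. The measure $P$ has density function $G_x(y)$, and its marginal on the leaves has density function $Z$. By Lemma~\ref{lem:star}(a), we have $\E Z^t\le2$ and $\|Z\|_2\le e^L$. Since $Z^{t-1}\ge1-t(1-Z)_+$, Lemma~\ref{lem:star}(b) with $h=Z$ gives
\[ \E_P[fZ^{t-1}]\ge\gamma/2-tK_0L/\Lambda\ge2\gamma/5. \]

Let $u=(u_1,\dots,u_t)$ consist of independent samples from $\mu_0$, and put
\[ b_j^u(x_j)=\prod_{i=1}^tg_j(u_i,x_j),\qquad z(u)=\prod_{j=1}^r\|b_j^u\|_1\qquad\text{and}\qquad B(u)=\prod_{j=1}^r\|b_j^u\|_2. \]
If $z(u)>0$, define probability measures $\pi_j^u=b_j^u\mu_j/\|b_j^u\|_1$, and let $\phi(u)$ be the mean of $f(u_i,x)$ for uniform $i\in[t]$ and $x\sim\pi_1^u\times\dots\times\pi_r^u$. Otherwise, let $\phi(u)=0$. As $\prod_jb_j^u(x_j)=\prod_iG_x(u_i)$, exchanging the order of summation shows that
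\begin{equation}\label{eq:mass}
\E z=\E Z^t\le2\qquad\text{and}\qquad\E[z\phi]=\E_P[fZ^{t-1}]\ge2\gamma/5.
\end{equation}

Call $u$ \emph{bad} if it has a repeated entry or if $\|b_j^u\|_1<\alpha^{1/8}\|b_j^u\|_2$ for some $j$. We have $z\le B$. Since $2rt\le\Lambda$, H\"older's inequality and (M2) give $\|B\|_2\le\prod_j\|g_j\|_{2rt}^t\le e^{rtL}$. A repeated entry occurs with probability at most $t^2\alpha^{3/4}$, and bad tuples of the second kind satisfy $z\le\alpha^{1/8}B$. By the Cauchy--Schwarz inequality and~\eqref{eq:alpha}, the bad tuples contribute at most
\[ (t\alpha^{3/8}+\alpha^{1/8})e^{rtL}\le\gamma/10 \]
to $\E[z\phi]$. So by~\eqref{eq:mass}, there is a tuple $u$ that is not bad and has $z(u)>0$ and $\phi(u)\ge3\gamma/20\ge\gamma/8$.

Let $U=\{u_1,\dots,u_t\}$ and $\pi_j'=\pi_j^u$. Then (iii) holds. The kernel $g_j$ is positive on $U\times\supp\pi_j'$, so (ii) follows from the admissibility of $P$. Finally, for every $v\in\supp\mu_j$,
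\[ \pi_j'(v)=\frac{b_j^u(v)\mu_j(v)}{\|b_j^u\|_1}\le\frac{\|b_j^u\|_2}{\|b_j^u\|_1}\sqrt{\mu_j(v)}\le\alpha^{-1/8}\alpha^{3/8}=\alpha^{1/4}, \]
which is (i).
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have determined the order of the largest blow-up forced by a given density of copies of a graph, and found exponents for triple and quadruple systems that do not depend on the hypergraph being blown up. Several questions remain.

\subsection{The optimal exponent}
In Theorem~\ref{thm:triples}, the colours of pairs carry $L=\Theta(m)$ bits. Faithful cloning allows a total error of only $O(1)$ over $m$ clones, which forces $\Lambda\approx mL$ and hence $\log n\gtrsim m^3$. In Theorem~\ref{thm:graphs}, a total error of $O(L)$ is harmless, and $\Lambda\approx m+L$ suffices. A faithful procedure with this smaller value of $\Lambda$ would answer the following question.

\begin{problem}
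Does Theorem~\ref{thm:triples} hold with exponent $1/2$?
\end{problem}

\subsection{Higher uniformities}
Lemma~\ref{lem:positivity} needs the two random density functions to be independent. In higher uniformities, one meets expressions such as
\[ \E_y\,g_1(y,x_2,x_3)\,g_2(y,x_1,x_3)\,g_3(y,x_1,x_2), \]
in which any two factors share a variable besides $y$. We do not know an analogue of the Star Lemma for these.

\begin{problem}
For $k\ge4$, is there $\beta_k>0$ such that a positive density of copies of any $k$-graph $F$ forces $F(m)$ with $m=\Omega((\log n)^{\beta_k})$?
\end{problem}

\subsection{Spanning blow-ups}
Lang and Sanhueza-Matamala~\cite{LS24} conjectured that their bandwidth theorem holds with clusters of polylogarithmic size. For graphs, spanning blow-ups with logarithmic clusters have been studied by Wang and Wei~\cite{WW26}. Corollary~\ref{cor:tiling} suggests that, for $3$-graphs, the exponent in such a spanning result should be the same for all powers of a cycle.

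\end{document}
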